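\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{defn}[thm]{Definition}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\df}[1]{{\bf #1}}
\numberwithin{equation}{section}

\begin{document}

\title[]{A Dichotomy Theorem for Synchronous Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix any finite family of binary relations on a finite set, and consider the synchronous games whose rules are taken from this family. We prove that the existence of a perfect commuting operator strategy is either decidable in polynomial time, by path consistency, or undecidable. The same holds for approximate quantum strategies. This is the analogue, for these two models, of the dichotomy theorem for constraint satisfaction problems. The dividing line differs from bounded width, depends on the model, and is itself undecidable.
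\end{abstract}

\maketitle

\section{Introduction}

Helton, Meyer, Paulsen and Satriano \cite{HMPS} attached a *-algebra $\cl A(\cl G)$ to every synchronous game $\cl G$. Its representations describe the perfect strategies of $\cl G$ in the finite dimensional model $q$, the approximate model $qa$ and the commuting operator model $qc$. One of their aims was to find algorithms for the resulting chromatic numbers. Slofstra \cite{S1,S2} showed that no algorithm handles all games. Some families are nevertheless easy: 2-coloring games are, while 3-coloring games are not \cite{Ji,Ha}. So one fixes the relations that may appear as rules and asks which choices lead to a decidable problem.

For deterministic strategies this is the setting of the Feder--Vardi conjecture, proved by Bulatov \cite{Bu} and Zhuk \cite{Z1}: each choice of relations gives a problem that is in P or is NP-complete. For entangled strategies there are classifications over a two-element domain \cite{AKS,PS,CM,CJM}. Relations of bounded width give no quantum advantage \cite{C1,BZ}, and all others give some \cite{C2}. Undecidability is known for NP-hard problems that admit a commutativity gadget \cite{CM,CJM,CDZ}, and for homomorphism games whose target is an odd cycle \cite{CJM}, a complete graph on at least three vertices \cite{Cu,KN}, or one of certain graphs from association schemes \cite{CHJKM}. Even for graphs the general case is listed as a conjecture in \cite{KN}, and linear equations modulo an odd prime are listed as open in \cite{C2}.

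\subsection{The dichotomy}
We settle the question for every finite family of relations, in the models $qa$ and $qc$. The terms below are defined in Section \ref{sec:def}.

\begin{thm}\label{main}
Let $t\in\{qa,qc\}$ and let $\Gamma$ be a finite rule set. The following are equivalent.
\begin{enumerate}
\item It is decidable whether a $\Gamma$-game has a perfect $t$-strategy.
\item Every path consistent $\Gamma$-game has a perfect $t$-strategy.
\item $\Gamma$ is $t$-equivalent to a rule set of bounded width.
\end{enumerate}
When they hold, the problem in (1) is solvable in polynomial time.
\end{thm}

The classical theory begins by passing to a core and adding constants, that is, rules that prescribe an answer. Neither step is available here. A quantum endomorphism can merge two answers on part of the Hilbert space only, and a copy of the answer set inside a game need not commute with the other questions. These difficulties affect the statement as well as the proof: there are rule sets of unbounded width whose entangled problem is in P (Corollary \ref{cor:meta}). The main new steps of this paper are the construction of a core and a method for simulating constants with noncommuting projections.

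Our arguments use limits of strategies, and we do not obtain a dichotomy for the model $q$.

\subsection{Outline of paper}

Section \ref{sec:def} contains the definitions.

In Sections \ref{sec:lin} and \ref{sec:loop} we give two sources of undecidability, Latin squares and relations without loops.

In Section \ref{sec:core} we show that, apart from undecidable cases, $\Gamma$ is $t$-equivalent to a rule set whose quantum endomorphisms are all quantum permutations.

In Section \ref{sec:tree} we show that a failure of bounded width is always witnessed by trees with constants.

In Section \ref{sec:const} we turn such a witness into a reduction that uses no constants.

In Section \ref{sec:end} we complete the proof and draw some consequences.

\section{Synchronous Games and Rule Sets}\label{sec:def}

For binary relations, $R\circ S$ means ``first $R$, then $S$'', and $U+R$ is the set of $b$ with $(a,b)\in R$ for some $a\in U$. Equality is denoted by $\Delta$. A relation $R\subseteq S\times S'$ is \df{subdirect} if it projects onto both factors.

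\subsection{Games and solutions}
A \df{rule set} $\Gamma$ is a finite nonempty answer set $H$ with a finite indexed family of binary relations on $H$. A \df{$\Gamma$-game} $\cl G$ is a finite set of questions with a list of rules $(v,w,R)$, where $R\in\Gamma$ and $v=w$ is allowed. The questions $(v,w)$ must be answered by a pair in $R$, and equal questions must get equal answers. Thus $\cl A(\cl G)$ is generated by a projection valued measure (PVM) $(P_{v,a})_{a\in H}$ for each question $v$, subject to
\begin{equation}\label{eq:rule}
P_{v,a}P_{w,b}=0\quad\text{for each rule $(v,w,R)$ and each $(a,b)\notin R$.}
\end{equation}

By \cite{PSSTW,KPS}, $\cl G$ has a perfect $qc$-strategy if and only if there are PVMs satisfying \eqref{eq:rule} in a von Neumann algebra with a faithful normal tracial state $\tau$. It has a perfect $qa$-strategy if and only if, in addition, the algebra they generate can be taken to embed in $\cl R^\omega$. We fix $t\in\{qa,qc\}$ and call such a family a \df{solution}. In both models we may form direct sums, tensor products, corners, matrix amplifications and ultraproducts. The \df{support} of a solution at $(v,w)$ is the set of $(a,b)$ with $P_{v,a}P_{w,b}\ne0$, or equivalently $\tau(P_{v,a}P_{w,b})>0$.

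A rule set is itself a game, with question set $H$ and a rule $(a,b,R)$ for each $(a,b)\in R$. If $\Gamma'$ has the same index set, a \df{$t$-homomorphism} $\Gamma\to\Gamma'$ is a solution of this game with the relations of $\Gamma'$ as rules. It is an \df{endomorphism} if $\Gamma'=\Gamma$. A $t$-homomorphism $S$ can be composed with a solution $P$ by
\[ (S\circ P)_{v,b}=\sum_a S_{a,b}\otimes P_{v,a}.\]
We call $\Gamma$ and $\Gamma'$ \df{$t$-equivalent} if there are $t$-homomorphisms in both directions. They then have the same solvable games.

A game is \df{path consistent} if there are nonempty relations $R_{vw}$, one for each ordered pair of questions, with
\[ R_{vv}\subseteq\Delta,\qquad R_{wv}=R_{vw}^{-1},\qquad R_{vw}\subseteq R_{vu}\circ R_{uw},\]
and with $R_{vw}\subseteq R$ for each rule $(v,w,R)$. The largest family satisfying these inclusions is found in polynomial time by repeated composition and intersection. If $\cl A(\cl G)\ne0$, then the nonzero products $P_{v,a}P_{w,b}$ give such a family. In particular, solvable games are path consistent. We say that $\Gamma$ has \df{bounded width} if every path consistent $\Gamma$-game has a deterministic solution. By \cite{Ba} this agrees with the usual notion.

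\subsection{Invariant relations}
The game $H^n$ has a rule $(f,g,R)$ whenever $R\in\Gamma$ and $(f_i,g_i)\in R$ for all $i$. Its solutions are the quantum polymorphisms of \cite{CJM,CDZ}. We call an arbitrary $R\subseteq H\times H$ \df{invariant} if, for all $n$, every solution of $H^n$ has support in $R$ at each $(f,g)$ with all $(f_i,g_i)\in R$. The relations of $\Gamma$, $\Delta$ and $H\times H$ are invariant.

\begin{lemma}\label{lem:inv}
In a game with invariant rules, the union $R$ of the supports of all solutions at $(v,w)$ is invariant. In particular, invariant relations are closed under intersection, composition and inverse.
\end{lemma}
\begin{proof}
We may assume $R\ne\emptyset$. A direct sum gives one solution $S$ with support $R$. If $P$ solves $H^n$, then $Q_{u,a}=\sum_fP_{f,a}\otimes S_{u,f_1}\otimes\dots\otimes S_{u,f_n}$ solves the given game, and
\[ \tau(Q_{v,a}Q_{w,b})=\sum_{f,g}\tau(P_{f,a}P_{g,b})\prod_i\tau(S_{v,f_i}S_{w,g_i}).\]
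For $(a,b)\notin R$ each of these nonnegative terms vanishes.
\end{proof}

A solution of a linear system modulo $p$ assigns to the variables unitaries whose $p$-th power is $1$. Those in each equation $\sum a_ix_i=b$ must commute and satisfy $\prod x_i^{a_i}=e^{2\pi ib/p}$. We assume that no equation is empty and that every variable occurs. Solvability of systems modulo $2$ is undecidable, by \cite{S1} for $qa$ and \cite{S2} for $qc$; see \cite{KPS} for the tracial formulation.

\begin{defn}
We call $\Gamma$ \df{hard} if from each linear system $L$ modulo $2$ one can compute a game with invariant rules such that the following hold. If the game is solvable, so is $L$. If $L$ is solvable, the game has a solution in which questions joined by a rule commute.
\end{defn}

\begin{lemma}\label{lem:hard}
If $\Gamma$ is hard, then solvability of $\Gamma$-games is undecidable.
\end{lemma}
\begin{proof}
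Replace each rule $(v,w,R)$ by a copy of $H^{|R|}$, identifying $v$ and $w$ with tuples $f,g$ such that the $(f_i,g_i)$ list $R$. This enforces the rule. Each pair in $R$ extends to a deterministic solution of the copy, so commuting PVMs supported in $R$ extend as well.
\end{proof}

\section{Linear Systems and Latin Squares}\label{sec:lin}

We first pass from the modulus $2$ to an odd prime $p$. Systems modulo $p$ with a quantum solution but no classical one are constructed in \cite{C2,Fr}. We need one whose solution group contains suitable involutions.

Let $k$ be a finite field of characteristic $2$ with an element $\zeta$ of order $p$. Let $\Lambda$ be the group with generators $j$ and $u_P$, where $P$ runs over the rank one idempotents in $M_p(k)$, and the following relations. Each generator has $p$-th power $1$. If $P_1,\dots,P_p$ are pairwise orthogonal, then the $u_{P_i}$ commute and have product $j$.

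\begin{lemma}\label{lem:Lambda}
The group $\Lambda$ has a finite dimensional unitary representation $\sigma$ with $\sigma(j)=e^{2\pi i/p}$. Moreover, $j$ lies in the normal closure of finitely many elements $w$ with $w^2=1$.
\end{lemma}
\begin{proof}
Map $\Lambda$ to $GL_p(k)$ by $u_P\mapsto1+(\zeta-1)P$ and $j\mapsto\zeta$. Inducing a character of the central subgroup $\langle\zeta\rangle$ gives $\sigma$.

For a vector $v$ and a functional $\phi$ with $\phi(v)=1$, write $u(v,\phi)=u_{v\otimes\phi}$. Fix $v$ and $\psi\ne0$ with $\psi(v)=0$. If $\phi(v')=0$ and $\psi(v')=1$, then
\[ v\otimes\phi+v'\otimes\psi=v\otimes(\phi+\psi)+(v'-v)\otimes\psi,\]
and both sums are orthogonal. Hence
\begin{equation}\label{eq:w}
w(\phi):=u(v,\phi+\psi)^{-1}u(v,\phi)=u(v'-v,\psi)\,u(v',\psi)^{-1}.
\end{equation}
Two choices of $\phi$ admit a common $v'$ unless their difference lies in $k\psi$. Since $p\ge3$, any two choices can be joined through a third, so $w(\phi)$ does not depend on $\phi$. As $2\psi=0$, we get $w(\phi)=w(\phi+\psi)=w(\phi)^{-1}$.

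If all these elements are set equal to $1$, then by \eqref{eq:w} idempotents with the same range or the same kernel have the same generator. All $u_P$ are then equal, and $j=u_P^p=1$.
\end{proof}

\begin{prop}\label{prop:modp}
From a system $L$ modulo $2$ one can compute a system $L'$ modulo $p$ that is solvable if and only if $L$ is.
\end{prop}
\begin{proof}
The presentation of $\Lambda$ is a homogeneous linear system. Take copies $g^0$, $g^i$ and $g^{E,s}$ of it, where $g$ runs over the generators, $i$ over the variables of $L$, $E$ over its equations, and $s$ over the assignments satisfying $E$. Make the copies $(E,s)$ and $(E,s')$ commute for $s\ne s'$, using equations with a new variable. Add the equations
\[ g^0=\prod_sg^{E,s},\qquad g^i=\prod_{s:\,s_i=1}g^{E,s}\quad(i\in E),\qquad j^0=e^{2\pi i/p}.\]

A solution of $L$ gives a projection $f$ for each copy, namely $1$ or the projection for the event $x_i=1$ or $s$. Then $g\mapsto\sigma(g)\otimes f+1\otimes(1-f)$ solves $L'$.

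Conversely, in a solution of $L'$ the first two displayed equations hold for all $g\in\Lambda$, since both sides are homomorphisms. By Lemma \ref{lem:Lambda} there is $w$ with $w^2=1$ and $w^0\ne1$. The involutions $w^i$ commute with $w^0$, and they solve $L$ in the corner where $w^0=-1$.
\end{proof}

A \df{Latin square} is a set $T\subseteq D_1\times D_2\times D_3$, with $2\le|D_i|<\infty$, that projects bijectively onto each pair of factors. A \df{$T$-system} has variables of three sorts and constraints $T(x,y,z)$ and $x=d$. In a solution, the PVMs in each constraint commute and their joint spectrum satisfies it.

\begin{prop}\label{prop:latin}
From a system $L$ modulo $2$ one can compute a $T$-system that is solvable if and only if $L$ is.
\end{prop}
\begin{proof}
Fix $(d_1,d_2,e)\in T$ and identify the sorts through $T(x,d_2,z)$ and $T(d_1,y,z)$. Then $T$ becomes the multiplication table of a loop $D$ with identity $e$. The constraint $xy=z$, with $z$ new, only forces $x$ and $y$ to commute. We can therefore make all variables of a primitive positive formula commute. As in \cite{AKS,BZ}, every primitive positive construction then gives a reduction that preserves solvability in both directions.

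By the bounded width theorem \cite{BK,KKVW}, see \cite[Theorem 15.62]{Bo}, a finite structure primitively positively constructs $(\bb Z_p;+,1)$ for some prime $p$, unless it has polymorphisms $f,g$ with
\[ f(y,x,x)=f(x,y,x)=f(x,x,y)=g(y,x,x,x)=\dots=g(x,x,x,y).\]
The polymorphisms of $D$ with constants are idempotent loop homomorphisms. With $u=f(y,e,e)$ we would get $y=(uu)u$ and $y=((uu)u)u$. Then $u=e$ and $y=e$ for every $y$, which is false. Now apply Proposition \ref{prop:modp} if $p$ is odd.
\end{proof}

\section{The case of a relation without loops}\label{sec:loop}

A probability measure on $H\times H$ is \df{balanced} if its two marginals are equal, say to $\pi$. It is \df{linked} if, in addition, functions with $h(a)=h'(b)$ on its support must agree on the support of $\pi$.

\begin{thm}\label{thm:loop}
If an invariant relation $E$ with $E\cap\Delta=\emptyset$ carries a linked measure, then $\Gamma$ is hard.
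\end{thm}

We choose a measure on $E$ with the least possible correlation and study the case of equality. For the classical use of correlation in products, see \cite{KS}.

\subsection{Optimal measures}
For balanced $\mu$ on $E$ and real functions $h,h'$, put
\[ \Pi(h)=\sum\pi(a)h(a)^2,\qquad Q(h,h')=\sum\mu(a,b)h(a)h'(b).\]
We use one letter for a quadratic form and its polarization. Call $\mu$ \df{$r$-admissible} if $\Pi=A+B$ and $Q=N+B$, where $A,B\ge0$, $A(1)=0$ and
\[ 2|N(h,h')|\le r\big(A(h)+A(h')\big).\]
For fixed $r$, the pairs $(\mu,A)$ form a compact convex set. A connected component of a linked measure is $r$-admissible for some $r<1$, with $A$ the variance. No measure is $0$-admissible, since $Q$ is nonzero and has zero diagonal. Let $r\in(0,1)$ be the least possible value, and call the $r$-admissible measures \df{optimal}.

Let $\mu$ be optimal. If $h(a)=h'(b)$ on its support, then $2Q(h,h')=\Pi(h)+\Pi(h')$, which forces $A(h)=A(h')=0$. If $A(h)=0$, then $Q(h,h)=\Pi(h)$, so $h$ is constant on components. Hence the components of $\mu$ are optimal. When the support is connected, the kernel of $A$ consists of the constants, and $h(a)=h'(b)$ holds only for constant $h,h'$.

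View the support $C$ of an optimal $\mu$ as a digraph, and let $P:C^n\to E$ be a $t$-homomorphism. Put
\[ \nu(a,b)=\sum_{f,g}\mu^{\otimes n}(f,g)\,\tau(P_{f,a}P_{g,b}),\qquad \hat h(f)=\sum_ah(a)P_{f,a}.\]
Extend the forms to operator valued functions using $\tau$. Then $\Pi_\nu(h)=\Pi^{\otimes n}(\hat h)$ and $Q_\nu(h,h')=Q^{\otimes n}(\hat h,\hat h')$. For $S\subseteq\{1,\dots,n\}$ let $A_S=A^{\otimes S}\otimes B^{\otimes S^c}$ and $N_S=N^{\otimes S}\otimes B^{\otimes S^c}$. Taking $B_\nu(h)=B^{\otimes n}(\hat h)$ gives
\begin{equation}\label{eq:tensor}
\begin{gathered}
A_\nu(h)=\sum_{S\ne\emptyset}A_S(\hat h),\qquad N_\nu(h,h')=\sum_{S\ne\emptyset}N_S(\hat h,\hat h'),\\
2|N_S(\hat h,\hat h')|\le r^{|S|}\big(A_S(\hat h)+A_S(\hat h')\big).
\end{gathered}
\end{equation}
So $\nu$ is optimal.

Let $X$ be a connected digraph obtained by gluing powers of $C$. It follows that a $t$-homomorphism $X\to E$ lands in the union of all optimal supports. This union is an optimal support, by convexity. The projections for its components do not depend on the vertex of $X$, so a corner gives a $t$-homomorphism into one component.

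Among connected optimal supports, choose $C$ so that a $t$-homomorphism $C\to C'$ exists only if one exists from $C'$ to $C$. Within its $t$-equivalence class, choose $C$ with the fewest edges. Then:
\begin{itemize}
\item[(C1)] for $X$ as above, a $t$-homomorphism $X\to E$ yields one $X\to C$;
\item[(C2)] every $t$-homomorphism $C\to C$ uses every edge of $C$.
\end{itemize}

\subsection{The case of equality}
Let $\nu$ range over the balanced measures on $C$, and let $A$ range over all symmetric forms that annihilate constants. Put $B=\Pi_\nu-A$, $N=Q_\nu-B$ and
\[ \Phi(h,h')=r\big(A(h)+A(h')\big)+2N(h,h').\]
By minimality of $r$, it never happens that $B$ is positive definite and $\Phi$ is positive definite modulo constants. Separation gives maps $v,w,z$ from the vertices of $C$ to some $\bb R^d$ such that
\[ \sum_{l=1}^d\big(\Phi(v_l,w_l)+B(z_l)\big)\le0\quad\text{for all }(\nu,A),\]
where $z\neq0$ or $(v,w)$ is not constant. The left side is affine in $(\nu,A)$ and is nonnegative at an optimal pair with support $C$. So it vanishes identically. Take $A=0$. This shows that $(v,w)$ is not constant, and that there are functions $h,h'$ with
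\begin{equation}\label{eq:edge}
\langle v(a),w(b)\rangle=h(a)+h'(b)\quad\text{for }(a,b)\in C.
\end{equation}

For a $t$-homomorphism $P:C^n\to C$, define columns of operators
\[ V(f)=\sum_av(a)\otimes P_{f,a},\qquad W(f)=\sum_aw(a)\otimes P_{f,a}.\]

\begin{lemma}\label{lem:add}
We have $V(f)=\sum_iL_i(f_i)$ for some functions $L_i$. If $R_i$ is the join of the range projections of the differences $L_i(a)-L_i(b)$, then $R_1,\dots,R_n$ are pairwise orthogonal. For $n=1$ we have $R_1\ne0$.
\end{lemma}
\begin{proof}
The pair $(\nu,A_\nu)$ of \eqref{eq:tensor} is admissible, so $\Phi(v_l,w_l)=0$ for it. Since $r^{|S|}<r$ when $|S|\ge2$, we get $A_S(V)=A_S(W)=0$ for those $S$. Summing over $S\supseteq\{i,k\}$ shows that all mixed second differences vanish. Thus $V(f)=\sum L_i(f_i)$ and $W(f)=\sum M_i(f_i)$.

The term $S=\{i\}$ says that $(L_i,M_i)$ lies in the kernel of the semidefinite form $\Phi$ of $\mu$. As $A$ is definite modulo constants, the differences of $L_i$ and those of $M_i$ have the same linear span.

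By \eqref{eq:edge}, $V(f)^*W(g)=\hat h(f)+\hat h'(g)$ on the edges of $C^n$. In the space of functions on the edges of $C$ modulo constants, let $\cl X$ and $\cl Y$ be the functions of the tail and of the head. We saw that $\cl X\cap\cl Y=0$. Regard the last identity as a function of the $i$-th and $k$-th edges, modulo functions of one of them. Its only term in $\cl X\otimes\cl Y$ is $L_i(f_i)^*M_k(g_k)$. So this term vanishes, which gives $R_iR_k=0$.

If $n=1$ and $R_1=0$, then $V$ and $W$ are constant. By (C2), $v$ and $w$ then take equal values at the ends of every edge, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loop}]
Given $L$, take a set $I=\bb Z_2$ for each variable and the set $I$ of satisfying assignments for each equation. There is a restriction map $\rho:I\to I'$ from each equation to each of its variables. Form $X$ from the digraphs $C^I$ by identifying $f\in C^{I'}$ with $f\rho\in C^I$, and identifying equal constant functions. Put the rule $E$ on each edge. A solution of $L$ gives PVMs $(e_i)_{i\in I}$, and $P_{f,a}=\sum_{f(i)=a}e_i$ solves the game with the required commutation.

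For the converse, choose a $t$-homomorphism $S:C\to C$ for which the projection $R$ of Lemma \ref{lem:add} has the least trace. The minimum is attained, since the trace of a range projection can only drop in an ultraproduct. If the game is solvable, (C1) gives $P:X\to C$. For $S\circ P$ we have
\[ V(f)-V(g)=\sum_{a,b}\big(V_S(a)-V_S(b)\big)\otimes P_{f,a}P_{g,b}.\]
So on each $C^I$ the projections of Lemma \ref{lem:add} satisfy $\sum_iR_i\le R\otimes1$. The restriction to constant functions is a $t$-homomorphism $C\to C$ whose projection lies below $\sum_iR_i$. By minimality, $\sum_iR_i=R\otimes1$.

For $j\in I'$, the differences of $L_j$ are sums of differences of the $L_i$ with $\rho(i)=j$. Hence $R_j\le\sum_{\rho(i)=j}R_i$, and summing over $j$ gives equality. These PVMs solve $L$ in the corner determined by $R\otimes1$.
\end{proof}

\section{The Core of a Rule Set}\label{sec:core}

In this section and in Section \ref{sec:const} we assume that \emph{$\Gamma$ is not hard, and that no $t$-equivalent rule set has fewer answers}.

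\subsection{Orbits and orbitals}
Borrowing the terminology of quantum permutation groups \cite{LMR}, we call a minimal nonempty invariant relation an \df{orbital}, and call $O\subseteq H$ an \df{orbit} if its diagonal is an orbital. Let $\langle a,b\rangle$ be the least invariant relation containing $(a,b)$. For invariant $R$, let $R^\circ$ be the union of the orbitals in $R$. Write $R\equiv S$ if $R^\circ=S^\circ$.

\begin{lemma}\label{lem:e}
\begin{enumerate}
\item There is an endomorphism $e$ all of whose supports are unions of orbitals.
\item The orbits partition $H$. There are probability measures $\pi_O$ such that each orbital in $O\times O'$ is the support of a coupling of $\pi_O$ and $\pi_{O'}$. Every nonempty invariant relation in $O\times O'$ is subdirect.
\item $(R_1\circ\dots\circ R_k)^\circ\subseteq R_1^\circ\circ\dots\circ R_k^\circ$. Hence $\equiv$ respects composition and intersection.
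\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{lem:inv} and a direct sum, some endomorphism $U$ has support $\langle a,b\rangle$ at every $(a,b)$. The numbers $\tau(U_{a,c}U_{b,d})$ are the transition probabilities of a Markov chain on $H\times H$. It has positive holding probabilities, and its recurrent classes are the orbitals. Composition multiplies transition matrices. So an ultraproduct $e$ of the powers of $U$ has the limiting matrix, which proves (1).

An answer outside the orbits is not used by $e$ and could be deleted, contrary to minimality. The stationary measures give the rest of (2).

For (3), let $(a_0,a_k)$ lie in an orbital $\rho$, with $(a_{i-1},a_i)\in R_i$. The support of $e$ at $(a_0,a_k)$ is $\rho$. It lies in the composite of the supports at the $(a_{i-1},a_i)$.
\end{proof}

For nonempty invariant $R\subseteq O\times O'$, let $\overline R=\bigcup_n(R\circ R^{-1})^n\circ R$. This relation is invariant and is a bijection between a quotient of $O$ and a quotient of $O'$.

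\begin{lemma}\label{lem:rect}
We have $R\equiv\overline R$.
\end{lemma}
\begin{proof}
Suppose that an orbital $\rho\subseteq\overline R$ misses $R$. Then $\rho\circ R^{-1}$ has no loops. Its subset $\rho\circ(R^\circ)^{-1}$ is the support of a balanced measure, by Lemma \ref{lem:e}(2). Suppose $h(a)=h'(a')$ on this support. Then there is $h''$ on $O'$ with $h(a)=h''(b)$ on $\rho$ and $h'(a)=h''(b)$ on $R^\circ$. By Lemma \ref{lem:e}(3) the second equation also holds on $\rho$, so $h=h'$. The measure is linked, and Theorem \ref{thm:loop} makes $\Gamma$ hard.
\end{proof}

In particular, $\alpha\vee\beta\equiv\alpha\circ\beta$ for invariant equivalence relations on $O$. So each $\equiv$-class of these has a largest member. The largest members form a lattice $\cl L(O)$ whose meet is intersection. It is modular, since $(\alpha\circ\beta)\cap\gamma=\alpha\circ(\beta\cap\gamma)$ for $\alpha\subseteq\gamma$.

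A map between quotients of orbits is called invariant if its graph, pulled back to the orbits, is invariant. Two invariant maps that agree at one point agree everywhere. So the invariant permutations of $O/\alpha$ act freely.

\begin{lemma}\label{lem:cover}
Let $\nu$ cover $\alpha$ in $\cl L(O)$. Let $G(\alpha,\nu)$ be the group of invariant permutations of $O/\alpha$ with graph inside $\nu$. Every orbital $\rho\subseteq\nu$ lies in the graph of an element of $G(\alpha,\nu)$.
\end{lemma}
\begin{proof}
Put $R=\overline{\alpha\circ\rho\circ\alpha}$. The equivalence relations $R\circ R^{-1}$ and $R^{-1}\circ R$ lie between $\alpha$ and $\nu$. If both equal $\alpha$, then $R$ is the required permutation. Otherwise one of them is $\equiv\nu$, and so $\alpha\circ\rho\circ\alpha\equiv R\equiv\nu$. Then $\alpha\circ\rho\circ\alpha$ contains the diagonal, so $\rho\subseteq\alpha$.
\end{proof}

\begin{lemma}\label{lem:dist}
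The lattice $\cl L(O)$ is distributive.
\end{lemma}
\begin{proof}
Otherwise, being finite and modular, it contains distinct $\alpha_1,\alpha_2,\alpha_3$ that are covered by one element $\nu$ and have equal pairwise meets. Let $G_i=G(\alpha_i,\nu)$. Let $T\le G_1\times G_2\times G_3$ be the subgroup of triples whose graphs have a common pair. A triple in $T$ with two trivial entries is trivial. Since $\nu\equiv\alpha_j\circ\alpha_i$, the graph of each $g\in G_i$ meets $\alpha_j$ for $j\ne i$. Thus $T$ is a Latin square.

Given a $T$-system, take a question $w_0$ and a question for each variable and each constraint $T(x,y,z)$. Join all of them to $w_0$ by $\nu$. Join each constraint to its $i$-th variable by $\alpha_i$. For a constraint $x=g$, join $w_0$ to $x$ by the graph of $g$. Finally, for each variable $x$ of sort $i$ and each $j\ne i$, add a question joined to $x$ by $\alpha_i$ and to $w_0$ by $\alpha_j$.

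Fix $a_0\in O$ as the answer to $w_0$. For each $(g_i)\in T$ there is an element whose $\alpha_i$-classes are the translates by $g_i$ of those of $a_0$. Using these elements, a solution of the system gives one of the game with the required commutation.

Conversely, compose a solution of the game with $e$. Choose equivariant maps $s_i:O/\alpha_i\to G_i$. By Lemma \ref{lem:cover}, $s(b)s(a)^{-1}\in T$ for every pair $(a,b)$ in a support. In particular, the PVM of the coset $Ts$ is the same for all questions. The last rules make $s_i(x)$ commute with $s_j(w_0)$ for both $j\neq i$. These two and the coset determine $s(w_0)$, so $s_i(x)$ commutes with $s(w_0)$. In a corner where $s(w_0)$ is constant, the PVMs $s_i(x)s_i(w_0)^{-1}$ solve the system. By Proposition \ref{prop:latin}, $\Gamma$ is hard.
\end{proof}

\subsection{Coordinates}
Let $\beta\in\cl L(O')$ be meet irreducible, with unique cover $\beta^+$. Fix one quotient $Z=O'/\beta$ from each class of such quotients under invariant bijections, and put $G_Z=G(\beta,\beta^+)$. The \df{height} of $Z$ is the number of elements of $\cl L(O')$ above $\beta$. A \df{coordinate} of an orbit $O$ is an invariant map $O\to Z$.

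The kernels of the coordinates of $O$ are exactly the meet irreducible elements of $\cl L(O)$. Every element of $\cl L(O)$ is an intersection of kernels. By Lemma \ref{lem:dist} each kernel is \emph{prime}: if it contains $\alpha\cap\gamma$, then it contains $\alpha$ or $\gamma$.

\begin{thm}\label{thm:core}
Every endomorphism $U$ is a quantum permutation, that is, $\sum_cU_{c,a}=1$ for all $a$. The orbitals partition $H\times H$.
\end{thm}
\begin{proof}
Suppose that $a\ne b$ and that $\langle a,b\rangle$ meets $\Delta$. Then $a$ and $b$ lie in one orbit $O$. We construct an endomorphism $x$ with $x_a=x_b$. Identifying $a$ with $b$ then gives a smaller $t$-equivalent rule set, a contradiction.

If $\phi(a)=\psi(b)$ for coordinates $\phi,\psi:O\to Z$, then this equation holds throughout $\langle a,b\rangle$, so $\phi=\psi$. Hence there is a transversal $T_Z$ for the group of all invariant permutations of $Z$ such that $\phi(a)\in T_Z$ if and only if $\phi(b)\in T_Z$. Call $(c,\phi)$ \emph{normal} if $\phi(c)\in T_Z$. For each $c$ and each kernel there is one normal pair. Call normal pairs $(c,\phi)$ and $(d,\psi)$ \emph{tied} if $\phi(c)=\psi(d)$, or if $\{c,d\}=\{a,b\}$ and $\phi=\psi$.

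We construct PVMs $x_c$, each supported on the orbit of $c$, with $\phi(x_c)=\psi(x_d)$ for all tied pairs. Suppose that this holds for heights below $h$. Compose with $e$. This keeps those ties and puts all supports inside orbitals.

Take tied pairs with target $Z=O'/\beta$ of height $h$. The relation $\beta^+$ is an intersection of kernels of coordinates $\theta$ of smaller height. We may choose each $\theta$ so that $(c,\theta\phi)$ is normal, and it is then tied to $(d,\theta\psi)$. So $\phi(x_c)$ and $\psi(x_d)$ agree modulo $\beta^+$. By Lemma \ref{lem:cover}, each orbital in the support at $(c,d)$ meets a relation $\{\psi=g\phi\}$ with $g\in G_Z$, and so lies in it. Thus $\phi(x_c)$ and $\psi(x_d)$ agree modulo $G_Z$.

It remains to move these values to fixed representatives of their $G_Z$-orbits. Let $\alpha=\ker\phi$, and let $\delta$ be the intersection of all other kernels of height at most $h$ on the same orbit. Since $\alpha$ is prime, $\delta\not\subseteq\alpha$. So the relation $\{(u,u'):\phi(u')=g\phi(u)\}$ meets $\delta\circ\alpha$, and hence meets $\delta$, for every $g\in G_Z$. Its intersection with $\delta$ is subdirect. We can therefore relabel the outcomes of $x_c$ so as to move $\phi$ to the representative without changing the other coordinates of height at most $h$. Doing this for all normal pairs of height $h$ completes the induction.

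At the end compose with $e$ once more. Let $\rho$ be an orbital in the support at $(c,d)$, and put $R=\langle c,d\rangle$. Let $\lambda\in\cl L$ represent $\overline R\circ\overline R^{-1}$. Each kernel containing $\lambda$ gives, through $\overline R$, a tie between $c$ and $d$. Hence $\rho\subseteq\lambda\circ\overline R\equiv R$. So $x$ is an endomorphism. The ties of the second kind give $x_a=x_b$, as required.

We conclude that $U_{a,c}U_{b,c}=0$ for $a\ne b$ and every endomorphism $U$. So the column sums of $U$ are projections. They add up to $|H|$, so each equals $1$. The Markov chain of Lemma \ref{lem:e} is then doubly stochastic, and all its states are recurrent.
\end{proof}

Thus $\equiv$ is equality. Invariant relations between orbits satisfy $R=\overline R$, and the invariant equivalence relations on an orbit permute and form a distributive lattice.

\section{Trees and Path Consistency}\label{sec:tree}

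This section is combinatorial. It follows the theory of strong and stable subalgebras of Zhuk \cite{Z2} and Brady \cite[Section 3.15]{Br}, and uses the essential relations of Barto and Kazda \cite{BKa}. Those works argue with polymorphisms. We need all relations to be defined by trees, so we give a direct proof.

A \df{tree} is a finite tree with an invariant relation on each edge, in which some nodes are pinned to elements of $H$. A \df{labelling} is an assignment that obeys these conditions. A subset of $H^n$ is \df{definable} if it is the set of values of the labellings of a tree at $n$ distinct nodes. By grafting trees we may put any definable binary relation on an edge, and restrict any node to a definable set, its \df{list}.

A \df{pair} $(U,S)$ consists of definable sets $\emptyset\ne U\subseteq S$. Its \df{images} are the pairs $(U+Q,S+Q)$ with $Q$ definable and $U+Q\neq\emptyset$. They include the restrictions $(U\cap V,V)$ to definable sets $V\subseteq S$ that meet $U$. We call $U$ \df{projective} in $S$ if
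\[ \mathrm{OR}_n(U)=\{y\in S^n: y_i\in U\text{ for some }i\}\]
is definable for every $n$. This property passes to images.

\begin{defn}
A \df{literal} $(S;N,N')$ is a definable set with two disjoint projective subsets. A \df{Latin configuration} is a definable set $W$ with definable maps $\phi_i:W\to D_i/\theta_i$, $i=1,2,3$, whose joint image is a Latin square. Here $D_i$ and the equivalence relation $\theta_i$ are definable, and each nonempty definable subset of $D_i$ must meet one class or all classes.
\end{defn}

\begin{thm}\label{thm:tree}
If there is no literal and no Latin configuration, then $\Gamma$ has bounded width.
\end{thm}

We assume the hypothesis for the rest of the section.

\subsection{Centers}
If $R\subseteq S\times D$ is definable and subdirect, and $U=\{a:a+R=D\}$ is nonempty, we call $(U,S)$ a \df{center over $D$}. For $N\subseteq D$ we put $S_N=\{a\in S:a+R\supseteq N\}$, a definable set containing $U$.

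An \df{essential tree} of size $n$ has $n$ input nodes with pairs $(U_i,S_i)$ and lists $S_i$. No labelling has all inputs in the $U_i$, but for each input some labelling has all the other inputs in the $U_i$. Restricting an input to $U_i$ leaves an essential tree of size $n-1$.

\begin{lemma}\label{lem:center}
If there are arbitrarily large essential trees whose inputs all carry the same center $(U,S)$ over $D$, then $D$ has a proper projective subset.
\end{lemma}
\begin{proof}
Choose a maximal $N\subsetneq D$ for which there are arbitrarily large essential trees with inputs $(U,S_N)$. Fix $n$. Take such a tree of size $nk$, with $k$ large, and divide its inputs into $k$ groups of size $n$.

Suppose that each group has a labelling in which its inputs $x$ satisfy $N_x:=x+R\supsetneq N$ and all other inputs lie in $U$. Start with all inputs restricted to $U$, and enlarge a maximal set of lists to $S_{N_x}$ without creating a labelling. Each group retains an input that was not enlarged. These are the inputs of an essential tree with pairs $(U,S_{N_x})$. For large $k$, many have the same $N_x$, contrary to the choice of $N$.

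So for some group $x_1,\dots,x_n$, with the other inputs restricted to $U$, every labelling has $x_i+R=N$ for some $i$. Attach a leaf to each $x_i$ by $R$. These leaves define $\mathrm{OR}_n(N)$.
\end{proof}

If $\cl X$ is a class of pairs and $(U,S)\in\cl X$, we call $U$ an $\cl X$-subset of $S$.

\begin{lemma}\label{lem:P}
There is a class $\cl P$ of pairs, closed under images, with the following properties. Any two $\cl P$-subsets of one set meet. If $D$ is called \df{free} when it has no proper $\cl P$-subset, then no essential tree of size $3$ has centers over free sets as its inputs.
\end{lemma}
\begin{proof}
Start with the family $\cl D$ of all nonempty definable sets, and consider essential trees whose inputs are centers over members of $\cl D$. While one of size at least $3$ exists, we record a pair $(N,D)$ with $N\neq D$ and remove $D$ from $\cl D$, as follows.

If the sizes are unbounded, record a projective pair given by Lemma \ref{lem:center}. Otherwise take a tree of the largest size $n\ge3$, and an input $x$ whose center is given by $R\subseteq S\times D$. Among the values of $x$ when the other inputs are restricted, choose $c$ with $N=c+R$ maximal. Give $x$ the list $S_N$ and attach a leaf to it by $R$. The leaf ranges over $N$ when the other $n-1$ inputs are restricted, and over $D$ when any one of them is released. We call this a \emph{gate} for $(N,D)$, and record that pair. Attaching an edge gives a gate for any image.

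Let $\cl P$ consist of the images of the recorded pairs. Free sets are never removed, which gives the second claim. Suppose that two $\cl P$-subsets of one set are disjoint. They cannot both come from unbounded stages, as there is no literal. If one does, attach a gate for the other to each leaf of its $\mathrm{OR}_m$. This gives arbitrarily large essential trees at a bounded stage. If they come from bounded stages with sizes $n\ge n'\ge3$, join their gates at the leaves. This gives an essential tree of size $n+n'-2>n$ at the earlier stage. Both are impossible.
\end{proof}

Let $\cl C$ be the class of images of centers over free sets. Three $\cl C$-subsets of one set that meet pairwise have a common point, since otherwise they give an essential tree of size $3$. Call a nonempty definable set \df{plain} if it has no proper $\cl P$-subset and no proper $\cl C$-subset. An \df{anchor} is a $\cl P$-subset or an image of a center over a plain set.

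\begin{lemma}\label{lem:anchor}
An anchor of $S$ meets every $\cl P$-subset and every $\cl C$-subset of $S$.
\end{lemma}
\begin{proof}
Let $\cl X$ be $\cl P$ or $\cl C$, and suppose that $D$ has no proper $\cl X$-subset. It suffices to show that an $\cl X$-subset $V$ meets every image of a center over $D$. Pulling $V$ back, we reduce to a center $(U,S)$ itself. Let $N\subseteq D$ be maximal with $V\cap S_N\ne\emptyset$. Then $(V\cap S_N)+R$ is an $\cl X$-subset of $S_N+R=D$, so it equals $D$. By maximality $N=D$, and $S_D=U$.
\end{proof}

Call $D/\theta$ \df{simple} if $D$ is plain and $\theta$ is a maximal proper definable equivalence relation on it.

\begin{lemma}\label{lem:simple}
A definable subdirect relation $R$ from $S$ to a simple $D/\theta$ is a map or has a nonempty center. A definable subdirect relation between two simple quotients is full or a bijection.
\end{lemma}
\begin{proof}
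First let $R\subseteq S\times D$ be any definable subdirect relation in which every two elements of $D$ have a common neighbor. Suppose that every $k\ge2$ elements do, and fix $d_1,\dots,d_{k-1}$. The relation ``$x,y,d_1,\dots,d_{k-1}$ have a common neighbor'' is symmetric and has $d_1$ in its center. As $D$ is plain, it is full. By induction, $R$ has a nonempty center.

If the given $R$ is not a map, then $T=R^{-1}\circ R$ properly contains $\theta$, so $T^{2^j}$ is full for large $j$. By the first paragraph $T^{2^{j-1}}$ has a center, so it is full too. Hence $T$ is full, and $R$ has a center. For the last claim, apply this in both directions.
\end{proof}

\subsection{Stable sets}
For a definable $U\subseteq S$, write $U\le S$ if (a) $U$ contains an anchor of $S$, or (b) $U$ is a $\cl C$-subset of $S$, or (c) $U$ is a fiber of a definable map from $S$ onto a simple quotient.

\begin{lemma}\label{lem:step}
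\begin{enumerate}
\item If $U\le S$ and $Q\subseteq S\times S'$ is definable and subdirect, then $U+Q\le S'$.
\item If $U,V\le S$ meet, then $U\cap V\le V$.
\item If $U_1,U_2,U_3\le S$ meet pairwise, they have a common point.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is clear for types (a) and (b). For type (c), Lemma \ref{lem:simple} shows that $U+Q$ has type (c) or (a).

A subset of type (a) or (b) maps onto every simple quotient of $S$, since that quotient comes from a plain set. Two maps onto simple quotients are jointly onto or have the same kernel. In particular, by Lemma \ref{lem:anchor}, an anchor meets every $V\le S$. Part (2) now follows by restriction.

For (3), suppose that $U_1$ has type (a). Its anchor restricts to an anchor of $U_3$, which meets $U_2\cap U_3\le U_3$. The case of three sets of type (b) was noted above. If $U_1$ has type (b) and $U_3$ has type (c), then $U_1\cap U_2$ is a $\cl C$-subset of $U_2$. The set $U_3\cap U_2$ is $U_2$ or has type (c) in it, so the two meet.

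Finally, let the $U_i$ be fibers of $\phi_1,\phi_2,\phi_3$ with no common point. The joint image $T$ is not full, but its binary projections are. By Lemma \ref{lem:simple}, each section of $T$ is full or a bijection. If one section is full, then no section in another direction is a bijection, so $T$ is full. Hence $T$ is a Latin square. Restrict one coordinate to a nonempty definable set and apply Lemma \ref{lem:simple} to the other two. This shows that the set meets one class or all classes. We have found a Latin configuration, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tree}]
Call $V$ \df{stable} in $S$ if there is a chain $V\le\dots\le S$. We claim that Lemma \ref{lem:step} holds for stable sets. Part (1) is immediate. For the others use induction on $|S|$. We may assume that each $V_i$ is stable in a proper $U_i\le S$.

For (2), induction inside $U_1$ shows that $V_1\cap U_2$ is stable in $U_1\cap U_2$, hence in $U_2$. Induction inside $U_2$ then shows that $V_1\cap V_2$ is stable in $V_2$. For (3), we know that $U_1\cap U_2\cap U_3\ne\emptyset$. Induction inside $U_1$, $U_2$ and $U_3$ in turn replaces each $U_i$ by $V_i$.

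It follows that any pairwise intersecting family of stable sets has a nonempty stable intersection. Every definable set with more than one element has a proper subset of type (a), (b) or (c). So every stable set contains a stable point.

Take a path consistent game with its largest family $R_{vw}$. These relations are invariant, hence definable, and subdirect in $A_v\times A_w$, where $A_v$ is the domain of $R_{vv}$. Suppose that stable points $a_v\in A_v$ have been chosen for some questions, with $(a_v,a_w)\in R_{vw}$. For a new question $u$, the sets $a_v+R_{vu}$ are stable in $A_u$ and meet pairwise. Choose a stable point $a_u$ in their intersection. This process ends with a deterministic solution.
\end{proof}

\section{Simulating Constants}\label{sec:const}

We return to the assumptions of Section \ref{sec:core} and show that they exclude literals and Latin configurations.

\subsection{The reference}
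Every game in this section contains a copy of the game $H$, called the \df{reference}. A tree becomes a \df{gadget} by identifying each node pinned to $c$ with the reference question $c$. Each labelling is a deterministic solution of the gadget in which the reference is the identity. We only attach gadgets to questions whose intended PVMs commute. So in each reduction the intended solution extends, with the required commutation, and only the converse needs proof.

In a solution $P$, the reference is a quantum permutation $U$. We have $U_{c,a}U_{d,b}=0$ unless $(c,d)$ and $(a,b)$ lie in the same orbital. For $S\subseteq H$ put
\[ U_{S,a}=\sum_{c\in S}U_{c,a},\qquad \xi_y(S)=\sum_aU_{S,a}P_{y,a},\qquad p_y(S)=\tau(\xi_y(S)).\]
Then $p_y$ is a probability measure, and $p_y(B)=1$ if and only if $P_{y,a}\le U_{B,a}$ for all $a$. In general $\xi_y(S)$ is not a projection. It is one when $S$ is a union of orbits, up to a $p_y$-null set.

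\begin{lemma}\label{lem:xi}
The gadget of a definable set $B$ at $y$ forces $p_y(B)=1$. The gadget of a definable relation $R$ at $(y,z)$ forces $p_y(S)\le p_z(S')$ whenever $S+R\subseteq S'$, and equality implies $\xi_y(S)=\xi_z(S')$. The gadget of $\mathrm{OR}_n(N)$ forces $\sum_ip_{y_i}(N)\ge1$.
\end{lemma}
\begin{proof}
Consider one invariant rule $(y,z,R)$, and sets with $(S\times S'')\cap R=\emptyset$. Every term of
\[ \tau\big(\xi_y(S)^*\xi_z(S'')\big)=\sum_{a,b}\tau\big(P_{z,b}P_{y,a}\,U_{S,a}U_{S'',b}\big)\]
vanishes. Indeed, the first product is zero if $(a,b)\notin R$, and the second is zero if $(a,b)\in R$. Applying this also to $(y,y,\Delta)$, and using $\xi_y(H)=1$, we get
\[ \|\xi_z(S')-\xi_y(S)\|_2^2=p_z(S')-p_y(S)\quad\text{if }S+R\subseteq S'.\]
Also $p_c(\{c\})=1$ for the reference question $c$. The three claims follow by induction along the tree, using the union bound at each node.
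\end{proof}

Call a nonempty set $B$ \df{enforceable} if some game forces $p_y(B)=1$ and attains each element of $B$ deterministically with the identity reference. Nonempty definable sets are enforceable. If $B$ and $B'$ are enforceable, then the union $[B\times B']$ of the orbitals meeting $B\times B'$ is invariant, by Lemma \ref{lem:inv}. A \df{block} is a class of an invariant equivalence relation on an orbit.

\begin{lemma}\label{lem:block}
An enforceable subset $B$ of an orbit is a block.
\end{lemma}
\begin{proof}
The relation $\beta=[B\times B]$ is reflexive and equals $\overline\beta$, so it is an equivalence relation. Let $c$ be in the class containing $B$, and put $Q=[\{c\}\times B]$. Then $Q^{-1}\circ Q\supseteq\beta$ and $Q=\overline Q$, so $Q\circ\beta=Q$. Hence $(c,c)\in Q$, which means that $c\in B$.
\end{proof}

A \df{cell} of $Z=O'/\beta$ is a class of $\beta^+$, regarded as a subset of $Z$. The group $G_Z$ acts transitively on it. When we speak of definability or of lists, we identify a cell with its preimage in $O'$. The results of Section \ref{sec:core} give:
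\begin{itemize}
\item[(B1)] An invariant relation from an orbit to $Z$ is a coordinate, or all its value sets are unions of cells. A coordinate is constant on a block or maps it onto a union of cells.
\item[(B2)] A coordinate that is constant on the nonempty intersection of two blocks is constant on one of them.
\item[(B3)] Three blocks that meet pairwise have a common point.
\end{itemize}
Here (B2) is primeness, and (B3) is the Chinese remainder theorem for a distributive lattice of permuting equivalence relations.

For a coordinate $X:O\to Z$, the relations of a quantum permutation give
\[ r_{z,z'}:=U_{X^{-1}(z),a}=\sum_{X(b)=z'}U_{c,b}\qquad(X(c)=z,\ X(a)=z').\]
This depends only on $z,z'\in Z$, and $r_{gz,gz'}=r_{z,z'}$ for $g\in G_Z$. So the PVM $(r_{z,z'})_{z'}$ is the same, up to relabelling, for all $z$ in a cell $K$. We say that $F$ \df{commutes with $K$} if it commutes with this PVM.

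\begin{lemma}\label{lem:comm}
Let $x$ have list $K$ and let $z\in K$. If $F=\xi_x(z)$ is a projection, then it commutes with $K$.
\end{lemma}
\begin{proof}
Write $F=\sum_{z'}r_{z,z'}P_{x,z'}$. Then $r_{z,z'}F=FP_{x,z'}$. So $r_{z,z'}F=Fr_{z,z'}F$, which is self-adjoint.
\end{proof}

\subsection{Latin configurations}
A \df{copy} of a cell $K\subseteq Z$ is a nonconstant definable map $X:B\to K$. It is onto, by Lemma \ref{lem:block} and (B1). It is \df{rigid} if it is constant on $B\cap O$ for each orbit $O$.

\begin{lemma}\label{lem:copy}
If $K$ has no rigid copy, then every copy $X:B\to K$ is the restriction of an invariant relation that is single valued on $B$.
\end{lemma}
\begin{proof}
Consider the path from $B$ to $K$ in a tree defining $X$. Take as lists the sets of values in labellings. Each list then carries a copy, and adjacent values have the same image. We use induction from the end at $K$. Let $X_0$ on $B_0$ and $X_1$ on $B_1$ be consecutive copies, joined by the invariant relation $R$, and let $Y_1$ be the invariant extension of $X_1$. Put
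\[ Y_0=\big(R\cap[B_0\times B_1]\big)\circ Y_1.\]

Suppose that $X_0$ is nonconstant on a block $A_0=B_0\cap O$. The copy $X_1$ on $(A_0+R)\cap B_1$ is not rigid, so it is nonconstant on the part $A_1$ of this set in some orbit $O_1$. Let $A'$ be the block of elements of $A_0$ adjacent to $A_1$. For $a\in A'$, the coordinate $Y_1$ is constant on $(a+R)\cap A_1$. By (B2) it is constant on $(a+R)\cap O_1$. So $\kappa=(R\cap(O\times O_1))\circ Y_1$ is a coordinate of $O$. It equals $X_0$ on $A'$ and maps $A'$ onto $K$. By (B2), $\kappa$ is constant on each fiber of $X_0$ in $A_0$, so $\kappa=X_0$ on $A_0$.

Every orbital from $O$ in $R\cap[B_0\times B_1]$ therefore contains a pair with $\kappa(a_0)=Y_1(a_1)$. So $Y_0=\kappa$ on $O$.

Now suppose that $Y_0$ is not single valued at some $w\in B_0$. Then $w+Y_0\supseteq K$ by (B1). Choose $k\in K$ with $k\ne X_0(w)$. On $\{a\in B_0:k\in a+Y_0\}$ the map $X_0$ is nonconstant. By what we have just proved it is rigid there, a contradiction.
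\end{proof}

\begin{prop}\label{prop:nolatin}
There is no Latin configuration.
\end{prop}
\begin{proof}
Let $(W,\phi_i)$ be one, with Latin square $T$. Sections of $T$ identify the three quotients definably with one set $D$.

Suppose that some $\phi_i$ is nonconstant on a block $A=W\cap O$. Each block in $A$ maps to a point or onto $D$. If one fiber is a class of $\alpha$, the other $\alpha$-classes in $A$ miss its value, so each lies in a fiber. Hence the fibers are the classes of a single $\alpha$, which is covered by the relation $\gamma$ that has $A$ as a class. Take a coordinate whose kernel contains $\alpha$ but not $\gamma$. It maps $A$ onto a cell $K$ with the same fibers as $\phi_i$. We call these cells \emph{relevant}. Each is in definable bijection with $D$.

If there is a relevant cell $K$, then it has a rigid copy. Otherwise, regard $\phi_1,\phi_2$ as maps to $K$. There is a block inside a fiber of $\phi_2$ on which $\phi_1$ is nonconstant. By Lemma \ref{lem:copy} both are restrictions of coordinates. As they take values in one cell, they differ by an element of $G_Z$. This is impossible.

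Given a $T$-system, take a question with list $D_i$ for each variable and a question $w$ with list $W$ for each constraint $T(x,y,z)$. Join them by the gadgets of the $\phi_i$, and impose constants by lists. If there are relevant cells, also join each variable, by the definable bijections, to a new question in a rigid copy and to a new question in each relevant cell.

In Lemma \ref{lem:xi} the inequalities for a bijection add up to $1\le1$, so all are equalities. Hence $F^i_d=\xi_w(\phi_i^{-1}(d))$ depends only on the $i$-th variable of the constraint. These operators form a PVM, because of the rigid copy or, if there is no relevant cell, because $\phi_i$ is itself rigid. By Lemma \ref{lem:comm} they commute with all relevant cells.

For each $a$ we have $F^i_dP_{w,a}=U_{\phi_i^{-1}(d),a}P_{w,a}=q^i_dP_{w,a}$. Here $q^i_d$ is $0$, $1$, or a projection $U_{X^{-1}(z),a}$ with $z$ in a relevant cell. The $q$'s commute with each other and with the $F$'s. So the product of $F^1_{d_1},F^2_{d_2},F^3_{d_3}$ in any order equals $\xi_w\big(\bigcap_i\phi_i^{-1}(d_i)\big)$. Thus the $F$'s solve the $T$-system. By Proposition \ref{prop:latin}, $\Gamma$ is hard, contrary to our assumption.
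\end{proof}

\subsection{Literals}
For a literal $(S;N,N')$, impose both $\mathrm{OR}_2(N)$ and $\mathrm{OR}_2(N')$ on $(y,y')$. This \df{negation} allows all of $N\times N'$ and $N'\times N$. It forces
\[ p_y(N)\le p_y(S\setminus N')\le p_{y'}(N')\le p_{y'}(S\setminus N)\le p_y(N).\]
So it enforces $N\cup N'$, and $\xi_y(N)=\xi_{y'}(N')=1-\xi_y(N')$.

We say that $(S;N,N')$ \df{reaches} a literal $(S';M,M')$ if some definable $R\subseteq S\times S'$ meets both $N\times M$ and $N'\times M'$ and has $N+R\subseteq M$. In that case, join $y$ to $z$ by two paths. The first is negation, $R$, negation, and the second has two negations on each side of $R$. This allows all of $N\times M$ and $N'\times M'$. It forces $p_y(N')\le p_z(M')$ and $p_y(N)\le p_z(M)$, and hence
\begin{equation}\label{eq:tie}
\xi_y(N)=\xi_z(M).
\end{equation}
A literal is \df{rigid} if no orbit meets both of its projective subsets. If $(S';M,M')$ is rigid, then \eqref{eq:tie} is a projection.

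Suppose that a block has a proper projective subset. Apply a coordinate that is constant on the subset but not on the block, and restrict. This gives a cell $K$ with a projective point. All its points are then projective, by the action of $G_Z$. Negation enforces any two of them, so $|K|=2$ by Lemma \ref{lem:block}. We call such a $K$ a \df{binary cell}. It is a literal.

\begin{lemma}\label{lem:reach}
A binary cell $K=\{+,-\}$ reaches a rigid literal.
\end{lemma}
\begin{proof}
The order of the two points is irrelevant, since $G_Z$ interchanges them. Suppose that the lemma fails. Then $K$ has no rigid copy.

Consider the path from $K$ to $K$ in a tree defining $\mathrm{OR}_2(+)$, with the sets of values in labellings as lists. Say that a value \emph{sees} those points at the first end that are compatible with it. Let $B'$ be the first list in which some value sees both points. Let $B$ be the preceding list and $R$ the invariant relation from $B$ to $B'$. The point seen is a copy $X:B\to K$. By Lemma \ref{lem:copy} it is given by a coordinate on each orbit that meets $B$.

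Let $B''\subseteq B'$ be the set of values that see $+$, and let $Y$ be the set of those that see both points. Let $M$ be the set of values compatible with $-$ at the second end. These see only $+$. So $K$ reaches the literal $(B'';Y,M)$, and some orbit $O$ meets both $Y$ and $M$.

Let $Y\cap O$ be a class of $\alpha$. Choose a minimal $\gamma\not\subseteq\alpha$ in $\cl L(O)$ that has a class $A\subseteq B''$ meeting $Y$. An orbital in $\gamma\setminus\alpha$ carries $Y\cap A$ to a projective subset $M_A$ of $A$ that misses $Y$. The set $C=(A+R^{-1})\cap B$ has the disjoint projective subsets $C\cap X^{-1}(-)$ and $(M_A+R^{-1})\cap B$. The cell $K$ reaches this literal, so some orbit $O'$ meets both subsets.

Thus there is $b\in M_A$ such that $X$ is constant on the nonempty set $(b+R^{-1})\cap C\cap O'$, while $X$ is nonconstant on $C\cap O'$. By (B2), $\kappa=(R^{-1}\cap(O\times O'))\circ X$ is a coordinate of $O$. We have $\kappa(b)=+$, and $\kappa(w)=-$ for some $w\in Y\cap A$. The minimality of $\gamma$ shows that $\kappa(A)=K$ and that $\gamma\cap\ker\kappa\subseteq\alpha$. Hence $\kappa$ is constant on $Y\cap A$.

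On the other hand, $X$ restricted to $(w+R^{-1})\cap B$ is a copy, so it is nonconstant on the part of this set in some orbit $O''$. By (B2), every element of the block $A''=((B\cap O'')+R)\cap O$ is adjacent to both fibers of $X$. So $w\in A''\cap A\subseteq Y$. By (B2) again, $\kappa$ is constant on $A''$. Then $(R\cap(O''\times O))\circ\kappa$ is a coordinate of $O''$ with the constant value $-$ on $B\cap O''$. It agrees with $X$ at one point and hence everywhere. But $X$ is nonconstant on $B\cap O''$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:nand}
If a literal exists, then there are a literal $(S;N,N')$ and a gadget at one question $y$, allowing all of $N\cup N'$, with the following properties. It makes $F=\xi_y(N)=1-\xi_y(N')$ a projection. If $y$ and $y'$ both carry this gadget and are joined by $\mathrm{OR}_2(N')$, then $\xi_y(N)\,\xi_{y'}(N)=0$.
\end{lemma}
\begin{proof}
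Take a binary cell as the literal if there is one, and any literal otherwise. Consider the path in a tree defining $\mathrm{OR}_2(N')$. Let $B_j$ be the set of values of its $j$-th node, and let $N_j$ be the image of $N$ there. Thus $N_j$ is projective in $B_j$, $N_0=N$, and the last $N_j$ is $N'$. If a coordinate $\kappa$ is constant on a nonempty $N_j\cap O$ but not on $B_j\cap O$, call the cell containing $\kappa(N_j\cap O)$ \emph{relevant}. It is a binary cell.

If there are no binary cells, then no cell is relevant and the literal is rigid. The gadget is then a negation. Otherwise our literal reaches every relevant cell along the path, and it reaches a rigid literal by Lemma \ref{lem:reach}. Join $y$ to a new question in each of these as in \eqref{eq:tie}. In both cases $F$ is a projection, and by Lemma \ref{lem:comm} it commutes with all relevant cells.

For each orbit $O$ meeting $N_j$, call a coordinate \emph{good} if it is constant on $N_j\cap O$ with value in a cell that commutes with $F$. Let $\tilde N_j$ consist of the elements of these orbits that agree with $N_j$ in all good coordinates. Then $\tilde N_j\cap B_j=N_j$. The projections $Q_{j,a}=U_{\tilde N_j,a}$ commute with $F$, since each is $0$ or a product of projections $r_{z,z'}$ that do.

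\emph{Claim.} Let $\rho\subseteq O\times O'$ be an orbital in the relation on the $j$-th edge that meets $B_j\times B_{j+1}$. If $(c,d)\in\rho$, $c\in\tilde N_j$ and $d\in B_{j+1}$, then $d\in N_{j+1}$.

Apply (B3) to $B_j\cap O$, $\tilde N_j\cap O$ and $B_{j+1}+\rho^{-1}$. This gives $(c_1,d_1)\in\rho$ with $c_1\in N_j$ and $d_1\in N_{j+1}$. Let $\kappa$ be a good coordinate for $N_{j+1}\cap O'$. By (B2) it is constant on $B_{j+1}\cap O'$ or on $N_j+\rho$. In the second case $\rho\circ\kappa$ is a good coordinate for $N_j\cap O$. In either case $\kappa(d)=\kappa(d_1)$. This proves the claim.

Let $y_j$ be the $j$-th question on the path. We show by induction that $\xi_{y_j}(N_j)^*F=F$, which holds for $j=0$. The statement for $j$ gives $F=\sum_aFQ_{j,a}P_{y_j,a}$. With $V=B_{j+1}\setminus N_{j+1}$ we get
\[ \sum_b\tau\big(P_{y_{j+1},b}(1-Q_{j+1,b})F\big)=\sum_{a,b}\tau\big(P_{y_j,a}P_{y_{j+1},b}\,U_{V,b}Q_{j,a}\,F\big).\]
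If $P_{y_j,a}P_{y_{j+1},b}\ne0$, then the orbital of $(a,b)$ is as in the claim, so $U_{V,b}Q_{j,a}=0$. Thus the right side vanishes. Each term on the left is the trace of a product of two projections, so $P_{y_{j+1},b}(1-Q_{j+1,b})F=0$. Summing over $b$ gives the statement for $j+1$.

At the end of the path we obtain $(1-\xi_{y'}(N))F=F$.
\end{proof}

\begin{prop}\label{prop:noliteral}
There is no literal.
\end{prop}
\begin{proof}
Suppose that there is one, and let $L$ be a system modulo $2$. For each equation $E$ and satisfying assignment $s$, take a question $y_{E,s}$ with the gadget of Lemma \ref{lem:nand}. Join two of these by $\mathrm{OR}_2(N')$ if the assignments disagree on some variable. For each $E$, impose $\mathrm{OR}_n(N)$ on its $n$ questions $y_{E,s}$. The intended answer to $y_{E,s}$ is a fixed element of $N$ on the event $s$, and a fixed element of $N'$ otherwise.

In any solution, the projections $F_{E,s}=\xi_{y_{E,s}}(N)$ are orthogonal for disagreeing assignments. By Lemma \ref{lem:xi}, $\sum_s\tau(F_{E,s})\ge1$, so $\sum_sF_{E,s}=1$. These PVMs solve $L$. So $\Gamma$ is hard, contrary to our assumption.
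\end{proof}

\section{The Dichotomy and Some Consequences}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (1), and replace $\Gamma$ by a $t$-equivalent rule set with the fewest answers. By Lemma \ref{lem:hard} it is not hard. By Propositions \ref{prop:nolatin} and \ref{prop:noliteral} and Theorem \ref{thm:tree}, it has bounded width. This is (3).

Assume (3), with $\Gamma'$ of bounded width. The $t$-homomorphism $\Gamma\to\Gamma'$ shows that $\Gamma$ is a path consistent $\Gamma'$-game, so there is a deterministic homomorphism $\Gamma\to\Gamma'$. A path consistent $\Gamma$-game is therefore path consistent over $\Gamma'$, and it has a deterministic solution there. Composing with $\Gamma'\to\Gamma$ gives (2).

If (2) holds, then path consistency decides the problem in polynomial time.
\end{proof}

In the tractable case, $\cl A(\cl G)\neq0$ already implies that $\cl G$ has a perfect $t$-strategy. So the algebraic, hereditary and C*-strategies of \cite{HMPS} exist for exactly the same games.

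The restriction to binary rules is inessential. In the usual entangled version of a constraint satisfaction problem, one asks for PVMs that commute within each constraint and satisfy it.

\begin{cor}
For $t\in\{qa,qc\}$, the entangled constraint satisfaction problem of any finite relational structure is in P or is undecidable.
\end{cor}
\begin{proof}
Take as answers the elements of the structure and the tuples of its relations, and take the coordinate maps as rules. Each instance becomes a game. Conversely, a game is unsolvable if some question is required to have two different sorts. Otherwise, identifying questions attached to the same coordinate of a tuple and adding missing coordinates turns it into an instance.
\end{proof}

The last result shows that the dividing line has no computable description. Given a synchronous game $\cl G$, let $\Gamma_{\cl G}$ have the pairs (question, answer) as its answers. For each pair of questions $v,w$, give it the relation consisting of the winning pairs $((v,a),(w,b))$.

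\begin{cor}\label{cor:meta}
If $\cl G$ is path consistent, then the problem for $\Gamma_{\cl G}$ is in P if $\cl G$ has a perfect $t$-strategy, and is undecidable otherwise. Consequently:
\begin{enumerate}
\item some rule sets of unbounded width are in P for both models;
\item no algorithm decides which side of Theorem \ref{main} a rule set lies on;
\item some rule set is in P for $qc$ and undecidable for $qa$.
\end{enumerate}
\end{cor}
\begin{proof}
The rules of a path consistent $\Gamma_{\cl G}$-game assign a unique question of $\cl G$ to each question that they mention. So a solution of $\cl G$ solves all such games. Conversely, $\cl G$ is one of them. Now use Theorem \ref{main}(2).

For (1), take the magic square game. For (2), use \cite{S1,S2} and the fact that path consistency is decidable. For (3), take a synchronous game with a perfect $qc$-strategy and no perfect $qa$-strategy, which exists by \cite{JNVWY}.
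\end{proof}

We close with two questions.

\begin{prob}
Is there a dichotomy for the model $q$? Our proof takes limits in Theorem \ref{thm:loop} and in Lemma \ref{lem:e}.
\end{prob}

\begin{prob}
Is there a dichotomy for the C*-strategies or the algebraic strategies of \cite{HMPS}, where no trace is available?
\end{prob}

\end{document}
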